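# Irreducible Artin groups of infinite type are acylindrically hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible Artin group of infinite type has a non-elementary acylindrical action on a quasi-tree in which all proper parabolic subgroups have bounded orbits. This settles the acylindrical hyperbolicity conjecture and the weak malnormality conjecture for Artin groups. The main tool is an analogue of annular subsurface projection for spherical objects in a Calabi–Yau category.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$, with Artin group $A$ and Coxeter group $W$. For $J\subseteq S$, let $A_J$ and $W_J$ be the subgroups generated by $J$. The conjugates of the $A_J$ are the *parabolic subgroups*. We call $J$ *spherical* if $W_J$ is finite, and *connected* if the pairs with $m_{st}\ge3$ form a connected graph on $J$. The group $A$ is *irreducible* if $S$ is connected, and of *infinite type* if $S$ is not spherical.

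An isometric action is *acylindrical* if for each $r$ there are $R,B$ such that, for any two points at distance at least $R$, at most $B$ elements move both points by at most $r$. A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a hyperbolic space [Os].

### Previous results

It is conjectured that every irreducible Artin group of infinite type is acylindrically hyperbolic ([Ha, Conjecture B], [KO, Problem 1.1]). The main known cases are:

* groups with some $m_{st}=\infty$ (Kato–Oguni [KO], extending Charney–Morris-Wright [CM]);
* Euclidean groups (Calvez [Ca]);
* two-dimensional groups (Vaskou [Va]), and extensions such as many locally reducible groups (Mastrocola [Ma]).

In irreducible spherical type of rank at least two, $A/Z(A)$ is acylindrically hyperbolic (Calvez–Wiest [CW]). The general case with all $m_{st}$ finite has remained open. To my knowledge it was open even for $E_n$ with $n\ge10$, and for $[3,3,3,5]$.

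Charney, Martin and Morris-Wright [CMM] conjectured that every proper parabolic subgroup $P$ of an irreducible Artin group is *weakly malnormal*, meaning that $P\cap gPg^{-1}$ is finite for some $g$. They proved this for several classes, including spherical, two-dimensional and even FC-type groups.

In 2026 OpenAI announced solutions of the word problem and the $K(\pi,1)$ conjecture for all Artin groups [OA]. We do not assume those results.

### New results

**Theorem A.** *Let $A$ be an irreducible Artin group of infinite type. Then $A$ has a non-elementary acylindrical action on a quasi-tree in which every proper parabolic subgroup has bounded orbits. Moreover, every non-trivial conjugacy class of $A$ is infinite.*

**Corollary B.** *Let $A$ be any irreducible Artin group of rank at least two.*

1. *$A/Z(A)$ is acylindrically hyperbolic.*
2. *Every proper parabolic subgroup of $A$ is weakly malnormal.*
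3. *If $A$ has infinite type, then $A$ is SQ-universal, its reduced $C^*$-algebra is simple with a unique trace, and no finite-index subgroup of $A$ is a non-trivial direct product.*

### Method and credits

Retractions are a standard way to control an Artin group through its parabolic subgroups. Cisneros de la Cruz, Cumplido, Foniqi and Paris [CCFP] showed that a full system of retractions exists only for very special Coxeter matrices. We use instead *coarse* projections attached to rank-one parabolic subgroups, which exist for every Coxeter matrix.

The group $A$ acts by spherical twists on a 2-Calabi–Yau category. Write $\iota(X,Y)=\dim\operatorname{Hom}^*(X,Y)$. For spherical objects $R$ we construct pseudometrics $d_R$ that measure relative twisting about $R$ and satisfy
$$\iota(X,Y)\ \ge\ \bigl(d_R(X,Y)-2\bigr)\,\iota(R,X)\,\iota(R,Y).$$
This inequality (Theorem 5) is the main new ingredient. It implies the Behrstock inequality and the finiteness axiom needed for a projection complex [BBF, BBFS].

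The model is the annular projection of Masur–Minsky and Behrstock for surfaces. Intersection inequalities for powers of a single twist go back to Keating [Ke]. The ordering of syllables in Section 5 follows Clay–Leininger–Mangahas [CLM].

We also need a faithfulness statement (Corollary 4), for which I claim no priority. The strategy of using framing objects, weighted multiplicities in extreme cohomological degrees, and comparison with harmonic vectors is, as I recall it, that of [OA]. Section 3 gives a complete proof.

Until the proof of Corollary B, $A$ is irreducible of infinite type. In particular $|S|\ge2$.

## 2. The categorical action

Put $a_{ss}=0$ and $a_{st}=2\cos(\pi/m_{st})$ for $s\neq t$, so that $a_{st}=2$ if $m_{st}=\infty$. A subset $J$ is spherical exactly when the matrix $2\,\mathrm{Id}-(a_{st})_{s,t\in J}$ is positive definite. For connected $J$, Perron–Frobenius theory gives two facts. If $J$ is spherical, the inverse of this matrix has strictly positive entries. Otherwise there is a strictly positive vector $\zeta$ with
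$$2\zeta_s\le\sum_{t\in J}a_{st}\zeta_t\qquad(s\in J).\tag{1}$$

### Unfolding

We use the unfolding construction of Crisp and Paris [Cr, Pa], with Perron–Frobenius weights as in [HL].

For each pair $e=\{s,t\}$ with $m_{st}\ge3$, let $G_e$ be a path with $m_{st}-1$ vertices, or a triangle if $m_{st}=\infty$. Its adjacency matrix has a positive eigenvector $\mu_e$ with eigenvalue $a_{st}$. On $S\times\prod_eG_e$, join $(s,u)$ to $(t,u')$ if $e=\{s,t\}$ is such a pair, $u_e$ is adjacent to $u'_e$, and all other coordinates agree.

Let $I$ be one connected component of this graph, and write $i\sim j$ for adjacency. Let $I_s$ be the set of its vertices over $s$, and put $I_J=\bigcup_{s\in J}I_s$. Each $I_s$ is non-empty and spans no edge. The weights $\mu_{(s,u)}=\prod_e\mu_e(u_e)$ satisfy
$$\sum_{i\in I_s,\ i\sim j}\mu_i=a_{st}\mu_j\qquad(j\in I_t).\tag{2}$$
If $2\le m_{st}<\infty$, then $I_s\cup I_t$ spans a disjoint union of paths with $m_{st}-1$ vertices.

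### The category

Attach two new leaves to every vertex of $I$. Take the zigzag algebra [HK] of the resulting graph over $\mathbb F_2$, graded by path length and regarded as a dg algebra with zero differential. Let $\mathcal D$ be the triangulated category generated by its indecomposable projective modules. Denote these by $E_i$ for $i\in I$, and by $P_i,Q_i$ for the two leaves at $i$.

We use the following standard properties; see [HK, ST, BT].

* The spaces $\operatorname{Hom}^*(X,Y)=\bigoplus_k\operatorname{Hom}(X,Y[k])$ are finite-dimensional, and $[2]$ is a Serre functor. Hence $\iota$ is symmetric. We call $X,Y$ *orthogonal* if $\iota(X,Y)=0$.
* The generators $E_i,P_i,Q_i$ are the simple objects of the finite-length heart $\mathcal H$ of a bounded t-structure. Each is *spherical*: its graded endomorphism algebra has basis $1,\varepsilon$, in degrees $0,2$. Between distinct generators, $\operatorname{Hom}^*$ is one-dimensional in degree $1$ if the vertices are adjacent, and zero otherwise.
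* A spherical object $R$ defines an autoequivalence $T_R$, with triangles
$$\operatorname{Hom}^*(R,X)\otimes R\to X\to T_RX,\qquad T_R^{-1}X\to X\to\bigoplus_k\operatorname{Hom}(X,R[k])^\vee\otimes R[k].$$
We have $T_RR\cong R[-1]$, and $\Phi T_R\Phi^{-1}X\cong T_{\Phi R}X$ for every exact autoequivalence $\Phi$.
* The twists $T_i=T_{E_i}$ satisfy the braid relation for adjacent vertices and commute for non-adjacent vertices.

Let $\widetilde A$ be the group generated by the $T_i$, $i\in I$, acting on isomorphism classes of objects. The formula $s\mapsto\prod_{i\in I_s}T_i$ defines a homomorphism $A\to\widetilde A$. Indeed, on each path in $I_s\cup I_t$, both alternating words of length $m_{st}$ become reduced expressions for the longest element of the corresponding symmetric group.

Let $\mathcal H_J\subset\mathcal H$ consist of the objects whose composition factors are among the $E_i$ with $i\in I_J$. Let $\mathcal D_J$ consist of the objects with cohomology in $\mathcal H_J$. Using composition multiplicities, define
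$$x_s^k(X)=\sum_{i\in I_s}\mu_i[H^kX:E_i],\qquad b_s^k(X)=\sum_{i\in I_s}\mu_i\bigl([H^kX:P_i]+[H^kX:Q_i]\bigr),$$
and put $y_s^k=b_s^k+\sum_ta_{st}x_t^k$.

An element of $A$ is *positive* if it is a product of elements of $S$. We write $\mathbf w$ for the positive lift of a reduced expression of $w\in W$.

**Lemma 1.** *Let $s\in S$, and let $\beta$ be positive.*

(a) *Elements of $A_J$ preserve the multiplicity in each $H^k$ of every simple object not in $\mathcal H_J$.*

(b) *$\beta^{-1}$ preserves $\mathcal D^{\le0}$. Hence $H^0(\beta^{-1}X)=H^0(\beta^{-1}H^0X)$ for $X\in\mathcal D^{\le0}$, and $H^0(\beta^{-1}\,\cdot\,)$ preserves surjections in $\mathcal H$.*

(c) *For every $X$ we have $\sum_k(-1)^k\bigl(x_s^k(X)+x_s^k(s^{-1}X)-y_s^k(X)\bigr)=0$. For $X\in\mathcal D^{\le0}$ we have*
$$x_s^0(X)+x_s^0(s^{-1}X)\ge y_s^0(X).$$

(d) *If $X,sX\in\mathcal D^{\le0}$, then $\operatorname{Hom}(X,E_i[k])=0$ for $i\in I_s$ and $k\le0$. Moreover, $H^0(\beta^{-1}s^{-1}X)$ surjects onto $H^0(\beta^{-1}X)$.*

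*Proof.* Part (a) follows from the twist triangles.

The functor $s^{-1}$ sends $E_i$ to $E_i[1]$ for $i\in I_s$, and sends every other simple object into $\mathcal H$. It therefore sends $\mathcal H$ into $\mathcal D^{[-1,0]}$, which gives (b).

On the Grothendieck group, $T_i^{-1}$ replaces the coefficient of $E_i$ by the sum of the neighbouring coefficients minus itself. Together with (2), this gives the identity in (c). Apply it to $M=H^0X$. Since $s^{-1}M\in\mathcal D^{[-1,0]}$, the inequality follows.

In (d), $\operatorname{Hom}(X,E_i[k])=\operatorname{Hom}(sX,E_i[k-1])=0$ for $k\le0$. So the cone of $s^{-1}X\to X$ lies in $\mathcal D^{\le-1}$. It stays there after applying $\beta^{-1}$. ∎

**Lemma 2.** *Let $J$ be spherical, and let $\Delta_J$ be the positive lift of the longest element of $W_J$.*

(a) *$\Delta_J[1]$ restricts to an autoequivalence of $\mathcal H_J$.*

(b) *Let $X\in\mathcal D$ and $\Lambda=\{g\in A_J:gX\in\mathcal D^{\le0}\}$. For any $g,g'\in\Lambda$ there are positive $\beta,\beta'\in A_J$ with $\beta g=\beta'g'\in\Lambda$.*

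*Proof.* (a) We claim that $\mathbf wE_i\in\mathcal H$ whenever $w\in W_J$, $s\in J$, $i\in I_s$ and $\ell(ws)>\ell(w)$. Induct on $\ell(w)$. If $w\ne1$, choose $t$ with $\ell(wt)<\ell(w)$. Write $w=w'u$, with $u\in W_{\{s,t\}}$ and $w'$ minimal in its coset. By induction, $\mathbf w'$ sends $\mathcal H_{\{s,t\}}$ into $\mathcal H$. So it suffices to prove the claim for $u$, that is, in rank two.

The same reduction applies to the symmetric group associated with a path in $I$, using the individual twists. There the rank-two cases are immediate: $T_jE_i\in\mathcal H$ for $j\neq i$, and $T_iT_jE_i\cong E_j$ for $j\sim i$. So the claim holds for paths. Now $\mathbf us$ is an alternating word of length at most $m_{st}$, so it unfolds to a reduced word on the path containing $i$. This proves the claim.

Writing $\Delta_J=\mathbf ws$ gives $\Delta_JE_i[1]=\mathbf wE_i\in\mathcal H_J$. Thus $\Delta_J[1]$ is a t-exact autoequivalence of $\mathcal D_J$, and (a) follows.

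(b) First suppose that $Y,sY,tY\in\mathcal D^{\le0}$ for distinct $s,t\in J$. We show that $\Delta_{\{s,t\}}Y\in\mathcal D^{\le0}$. Otherwise its top cohomology lies in a degree $k>0$, and belongs to $\mathcal H_{\{s,t\}}$ by Lemma 1(a). Part (a) then gives a non-zero map $Y\to N[1-k]$ with $N\in\mathcal H_{\{s,t\}}$. This contradicts Lemma 1(d).

We now use the Garside structure of $A_J$ [BS]. Write $g=\gamma c$ and $g'=\gamma'c$ with $\gamma,\gamma'$ positive, and choose a common left multiple $m$ of $\gamma,\gamma'$. Consider the finite set of right divisors $u$ of $m$ with $uc\in\Lambda$, and the moves $u\to su$ within this set.

By Lemma 1(b), both $\gamma$ and $\gamma'$ can be reached from $1$. By the preceding observation, two different moves $u\to su$ and $u\to tu$ can both be continued to $\Delta_{\{s,t\}}u$. By Newman's diamond lemma, $\gamma$ and $\gamma'$ can be continued to a common element. ∎

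## 3. Rigidity

For non-empty $J\subseteq S$, let $\mathcal G_J$ be the following graph. Its vertices *of type* $s\in J$ are the cosets $A_{J\setminus s}\,g$ with $g\in A_J$. Two vertices are adjacent if they have different types and the cosets intersect. This graph is connected when $|J|\ge2$.

For $X\in\mathcal D$ and $s\in J$, put
$$c_s^k=b_s^k(X)+\sum_{t\notin J}a_{st}x_t^k(X).$$
These numbers do not change when an element of $A_J$ is applied to $X$. Call $(X,\xi)$, with $\xi\in\mathbb R^J$, *admissible for $J$* if for all $s\in J$
$$c_s^k=0\quad(k>0),\qquad 2\xi_s\le c_s^0+\sum_{t\in J}a_{st}\xi_t .$$

For a vertex $v=A_{J\setminus s}g$, the number $f^k(v)=x_s^k(gX)$ is well defined by Lemma 1(a). Put $\varphi(v)=+\infty$ if $f^k(v)\neq0$ for some $k>0$. Otherwise put $\varphi(v)=f^0(v)-\xi_s$.

**Proposition 3.** *Let $(X,\xi)$ be admissible. If $\varphi(u)<0$ and $\varphi(v)\le0$, then there is a path from $u$ to $v$ in $\mathcal G_J$ on which $\varphi<0$, except possibly at the last vertex.*

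*Proof.* Induct on $|J|$. The base case $|J|=1$ is included in Step 4.

**Step 1: removing a zero.** Suppose $z^-,z,z^+$ is a path with $\varphi(z^-)<0=\varphi(z)$ and $\varphi(z^+)\le0$. Write $z=A_{J\setminus s}g$. Because $\varphi(z)=0$, the pair $(gX,\xi|_{J\setminus s})$ is admissible for $J\setminus s$.

The graph $\mathcal G_{J\setminus s}$ maps onto the set of neighbours of $z$, preserving adjacency and $\varphi$. By induction, we can replace $z^-,z,z^+$ by a path on which $\varphi<0$, except possibly at $z^+$.

Removing zeros from left to right, we see that it suffices to join $u$ to $v$ by a path on which $\varphi\le0$.

**Step 2: $J$ is disconnected.** If the types of $u$ and $v$ lie in different components of $J$, then $u$ and $v$ are adjacent. Otherwise apply the induction hypothesis to the component containing both types.

**Step 3: $J$ is connected and not spherical.** Choose $\zeta$ as in (1). Define the *height* of a vertex $z$ of type $s$ to be

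* $(0,0)$, if $\varphi(z)\le0$;
* $(0,\varphi(z)/\zeta_s)$, if $0<\varphi(z)<\infty$;
* $(k,f^k(z)/\zeta_s)$, if $\varphi(z)=\infty$ and $k$ is maximal with $f^k(z)\ne0$.

Each $f^k(z)$ is a non-negative integer combination of the $\mu_i$. So the heights are well ordered lexicographically.

Choose a path from $u$ to $v$ that minimises first the greatest height and then the number of vertices attaining it. Suppose this height $(k,\lambda)$ is not $(0,0)$. Consider the pair $(X,\xi+\lambda\zeta)$ if $k=0$, or $(X[k],\lambda\zeta)$ if $k>0$. It is admissible by (1). Its function is negative exactly at vertices of smaller height, and zero exactly at vertices of height $(k,\lambda)$.

Apply Step 1, for this pair, at the first highest vertex of the path. This contradicts minimality.

**Step 4: $J$ is connected and spherical.** By admissibility, each composition factor of $X$ in positive degree either lies in $\mathcal H_J$ or is orthogonal to $\mathcal D_J$. The truncation $\tau_{>0}X$ splits accordingly as $Y_1\oplus Y_2$. Replacing $X$ by the fibre of $X\to Y_2$ changes neither the $f^k$ nor the $c_s^k$. We may therefore assume $\tau_{>0}X\in\mathcal D_J$.

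Let $\Lambda$ be as in Lemma 2. Every vertex $A_{J\setminus s}g$ with $\varphi<\infty$ has a representative in $\Lambda$. Indeed, $\tau_{>0}(gX)\in\mathcal D_{J\setminus s}$, so Lemmas 1(b) and 2(a) give $\Delta_{J\setminus s}^{-k}g\in\Lambda$ for large $k$.

Suppose $J=\{s\}$ and $u\neq v$. Then $\{u,v\}=\{g,s^{-k}g\}$ with $g\in\Lambda$ and $k\ge1$. Lemma 1(d) and (c) give
$$\varphi(u)+\varphi(v)\ge\varphi(g)+\varphi(s^{-1}g)\ge c_s^0-2\xi_s\ge0,$$
a contradiction. From now on, $|J|\ge2$.

*Convexity on apartments.* Let $V$ be the real vector space with basis $(\omega_s)_{s\in J}$, and put $\alpha_s=2\omega_s-\sum_{t\in J}a_{st}\omega_t$. The finite group $W_J$ acts by $s\omega_s=\omega_s-\alpha_s$ and $s\omega_t=\omega_t$ for $t\ne s$. Its chambers form a complete simplicial fan, and
$$w\omega_s+ws\omega_s=\sum_{t\in J}a_{st}\,w\omega_t.\tag{3}$$

For $g\in\Lambda$, the rule $w\omega_s\mapsto A_{J\setminus s}\mathbf w^{-1}g$ maps the rays of the fan to vertices of $\mathcal G_J$, preserving adjacency. Call this the *apartment below $g$*. Pull back $\varphi$ and extend linearly on chambers to obtain $\varphi_g:V\to\mathbb R$. By (3), Lemma 1(c) and admissibility, $\varphi_g$ is convex across each wall. Hence it is convex.

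Thus $K_g=\{\varphi_g\le0\}$ is a convex cone. If $K_g$ is not a line, then $K_g\setminus\{0\}$ is path connected. Each cone of the fan meeting $K_g\setminus\{0\}$ has a ray in $K_g$. So in that case any two non-positive vertices of the apartment are joined by a path of non-positive vertices.

*Claim: $K_g\ne\mathbb R\alpha_t$ for every $t\in J$.* Suppose $K_g=\mathbb R\alpha_t$. Since $K_g$ has empty interior, $\varphi_g\ge0$ and $\varphi_g(\pm\alpha_t)=0$.

Let $\eta$ be the solution of $2\eta_s=c_s^0+\sum_{r\in J}a_{sr}\eta_r$. Positivity of the inverse matrix shows that either $\xi=\eta$, or $\xi_s<\eta_s$ for all $s$. In the second case, the convex function attached to $(X,\eta)$ would be negative at both $\alpha_t$ and $-\alpha_t$, which is impossible. So $\xi=\eta$.

Put $M=H^0(gX)$. For each subobject $N\subseteq M$ lying in $\mathcal H_J$, define a linear form on $V$ by
$$\lambda_N(\omega_s)=x_s^0(M/N)-\eta_s.$$
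The pair $(M/N,\eta)$ is admissible. Its convex function on the apartment below $1$ equals $\lambda_N$ on the dominant chamber, and is at most $\varphi_g$ by Lemma 1(b). Hence $\lambda_N\le\varphi_g$, which forces $\lambda_N(\alpha_t)=0$.

Apply this to consecutive terms of a composition series of $N$. The $\omega_t$-coordinate of $\alpha_t$ is non-zero, so no factor can be an $E_i$ with $i\in I_t$. Thus $x_t^0(N)=0$.

Now let $N$ be the largest subobject of $M$ in $\mathcal H_J$. Then $\Delta_J^{-1}(M/N)\in\mathcal H$. Otherwise its lowest cohomology lies in a degree $-k<0$ and belongs to $\mathcal H_J$. Lemma 2(a) then gives a non-zero map $N'[k-1]\to M/N$ with $N'\in\mathcal H_J$. This forces $k=1$ and contradicts the maximality of $N$.

Since $\Delta_J^{-1}N\in\mathcal H[1]$, it follows that $H^0(\Delta_J^{-1}M)=\Delta_J^{-1}(M/N)$. By induction on $\ell(w)$, equation (3) and the identity in Lemma 1(c) give
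$$\lambda_N(w\omega_s)=\sum_k(-1)^kx_s^k\bigl(\mathbf w^{-1}(M/N)\bigr)-\eta_s.$$
Taking $w$ to be the longest element shows that $\varphi_g=\lambda_N$ on the antidominant chamber. Therefore
$$\varphi_g(\omega_t)+\varphi_g(-\omega_t)=\lambda_0(\omega_t)-\lambda_N(\omega_t)=x_t^0(N)=0.$$
So $\omega_t\in K_g$. But $\omega_t\notin\mathbb R\alpha_t$, because $J$ is connected and $|J|\ge2$. This proves the claim.

*Moving into one apartment.* By Lemma 2(b), there is $g_0\in\Lambda$ such that both $u$ and $v$ have the form
$$z=A_{J\setminus s}\,\beta^{-1}g_0\qquad\text{with $\beta$ positive}.$$
Consider any such $z$ with $\varphi(z)\le0$. If $\beta$ is a reduced word, then $z$ lies in the apartment below $g_0$. Otherwise, the exchange condition applied to the longest reduced suffix gives $\beta=\beta_2\,t\,t\,\mathbf w$, with $\beta_2$ positive and $\ell(tw)>\ell(w)$.

Put $g=t^{-1}\beta_2^{-1}g_0$ and $z'=A_{J\setminus s}\mathbf w^{-1}g$. Both $g$ and $tg$ lie in $\Lambda$, so $\varphi(z')\le\varphi(z)$ by Lemma 1(d). In the apartment below $g$, the vertices $z'$ and $z$ correspond to $w\omega_s$ and $tw\omega_s$. If these vectors differ and $K_g$ is a line, that line must be $\mathbb R\alpha_t$, contrary to the claim. So $z$ and $z'$ are joined by a non-positive path.

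The vertex $z'$ is given by the shorter word $\beta_2t\mathbf w$. Repeating, we join $u$ and $v$ by non-positive paths to vertices $u',v'$ of the apartment below $g_0$, with $\varphi(u')<0$. The cone $K_{g_0}$ then has non-empty interior, so it is not a line. Hence $u'$ and $v'$ are also joined by a non-positive path. ∎

**Corollary 4.** *If $g\in A$ permutes the objects $E_i$ up to shift, then $g=1$.*

*Proof.* Write $gE_i\cong E_{\pi(i)}[k_i]$. Comparing $\operatorname{Hom}^*$ for adjacent vertices shows that all $k_i$ equal one integer $k$. Replacing $g$ by $g^{-1}$ if necessary, assume $k\ge0$.

Let $P=P_j$ with $j\in I_s$. For all $i$, we have $\operatorname{Hom}(gP,E_i[m])=0$ unless $m=k+1$. The only composition factor of $gP$ other than the $E_i$ is one copy of $P$, in degree zero. Considering the top cohomology shows that $gP\in\mathcal D^{\le0}$. Put $M=H^0(gP)$. Then $\operatorname{Hom}(M,E_i)=0$, and $\operatorname{Hom}(M,E_i[1])$ embeds in $\operatorname{Hom}(gP,E_i[1])$.

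If $k\ge1$, the Euler form of $M$ with each $E_i$ is therefore non-negative. By (2),
$$2x_r^0(M)-\sum_ta_{rt}x_t^0(M)\ge b_r^0(M)\qquad(r\in S).$$
Multiply by $\zeta_r$, with $\zeta$ as in (1) for $J=S$, and sum over $r$. The left side is at most zero and the right side is positive. Hence $k=0$.

By Serre duality, $\operatorname{Hom}(E_i,gP[m])=0$ unless $m=1$. So $gP=M$, and $M$ has no $E_i$ as a subobject or quotient. Its unique factor $P$ is thus both a subobject and a quotient, and splits off. The complement must vanish, so $gP\cong P$.

Apply Proposition 3 with $J=S$, $X=P$, $\xi_s=\mu_j/2$, and $\xi_t=0$ for $t\ne s$. The vertices $A_{S\setminus s}$ and $A_{S\setminus s}g$ are both negative. All negative vertices have type $s$, so no two are adjacent. Hence $g\in A_{S\setminus s}$.

This holds for every $s$. Since $A_J\cap A_{J'}=A_{J\cap J'}$ by van der Lek's theorem [vdL], we get $g=1$. ∎

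## 4. Twisting coordinates

From now on, objects are identified up to isomorphism and shift. Put
$$\mathcal S=\widetilde A\cdot\{E_i:i\in I\},\qquad\mathcal X=\widetilde A\cdot\{E_i,Q_i:i\in I\}.$$
We say $X,Y\in\mathcal X$ *overlap*, written $X\pitchfork Y$, if $X\neq Y$ and $\iota(X,Y)>0$.

A *gauge* for $R\in\mathcal S$ is an object $P\in\widetilde A\cdot\{P_i:i\in I\}$ with $\iota(R,P)=1$. For example, $gP_i$ is a gauge for $gE_i$.

**Theorem 5.** *To each $R\in\mathcal S$ with gauge $P$ one can associate, $\widetilde A$-equivariantly, a function*
$$\operatorname{tw}_{R,P}:\{X\in\mathcal X:X\pitchfork R\}\to\mathbb Z\quad\text{with}\quad\operatorname{tw}_{R,P}(T_RX)=\operatorname{tw}_{R,P}(X)+1,$$
*such that $d_R(X,Y)=\sup_P|\operatorname{tw}_{R,P}(X)-\operatorname{tw}_{R,P}(Y)|$ is a finite pseudometric satisfying*
$$\iota(X,Y)\ge\bigl(d_R(X,Y)-2\bigr)\,\iota(R,X)\,\iota(R,Y).\tag{4}$$

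*Proof.* Write $T=T_R$, $V_X=\operatorname{Hom}^*(R,X)$ and $v_X=\dim V_X$. Note that $v_{TX}=v_X$. For arbitrary objects $X,Y$, let $r(X,Y)$ be the rank of the composition map
$$\operatorname{Hom}^*(X,Y)\to\operatorname{Hom}_{\mathbb F_2}(V_X,V_Y).$$
Applying $\operatorname{Hom}^*(-,Y)$ to the twist triangle gives
$$\iota(TX,Y)=\iota(X,Y)+v_Xv_Y-2r(X,Y).\tag{5}$$
Add this to the same equation for the pair $(Y,TX)$. Since $\iota$ is symmetric and $T$-invariant, we obtain
$$r(X,Y)+r(Y,TX)=v_Xv_Y.\tag{6}$$

Let $X\in\mathcal X$ overlap $R$. *We claim that $r(X,T^mP)$ and $r(T^mP,X)$ cannot both be positive.* Suppose they are. Since $V_{T^mP}$ is one-dimensional, some homogeneous composite $X\to T^mP\to X$ acts non-trivially on $V_X$.

This composite is not invertible. Indeed, $T^mP$ is indecomposable and has a composition factor $P_j$, whereas $X$ has none. So the composite is the degree-two endomorphism $\varepsilon$, and $\varepsilon u\ne0$ for some homogeneous $u:R\to X$.

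By Serre duality there is a homogeneous $u':X\to R$ with $\varepsilon uu'\neq0$. Then $uu'$ is invertible, so $X$ is a summand of a shift of $R$. This gives $X=R$, a contradiction. The claim follows.

Put $r_m=r(T^mP,X)$. By the claim and (6),
$$r_m>0\ \Longrightarrow\ r_{m-1}=v_X.$$
By (5), $\iota(T^{m+1}P,X)-\iota(T^mP,X)=v_X-2r_m$. Since dimensions are non-negative, the $r_m$ can neither all equal $v_X$ nor all vanish. We may therefore define
$$\operatorname{tw}(X)=\operatorname{tw}_{R,P}(X)=\max\{m:r_m>0\}.$$
This integer is determined by the numbers $\iota(T^mP,X)$ and $v_X$. It is therefore equivariant, and $\operatorname{tw}(TX)=\operatorname{tw}(X)+1$. Using (6) once more, we have
$$r(T^mP,X)=v_X\ \text{ for }m<\operatorname{tw}(X),\qquad r(X,T^mP)=v_X\ \text{ for }m\ge\operatorname{tw}(X)+2.$$

Suppose $k=\operatorname{tw}(Y)-\operatorname{tw}(X)\ge3$, and take $m=\operatorname{tw}(X)+2$. Then all linear maps $V_X\to V_{T^mP}$ and $V_{T^mP}\to V_Y$ are induced by morphisms. Their composites span $\operatorname{Hom}_{\mathbb F_2}(V_X,V_Y)$, so $r(X,Y)=v_Xv_Y$.

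The same holds with $T^jX$ in place of $X$ for $0\le j\le k-3$. Applying (5) repeatedly gives
$$0\le\iota(T^{k-2}X,Y)=\iota(X,Y)-(k-2)v_Xv_Y.$$
This holds for every gauge, which proves (4) and the finiteness of $d_R$. ∎

Any assertion about $d_R(X,Y)$ below includes the assertion that $X$ and $Y$ overlap $R$.

**Corollary 6.** *Let $X,Y\in\mathcal X$.*

(a) *If $d_R(X,Y)\ge4$, then $X\pitchfork Y$ and $\iota(X,Y)\ge2\max\{\iota(R,X),\iota(R,Y)\}$. If moreover $X\in\mathcal S$, then $d_X(R,Y)\le2$.*

(b) *The set $\Omega(X,Y)=\{R\in\mathcal S:d_R(X,Y)\ge7\}$ has at most $|I|\,\iota(X,Y)^2$ elements.*

(c) *The function $\operatorname{tw}_{E_i,P_i}$ is invariant under $T_j$ whenever $j\ne i$ and $j\not\sim i$.*

*Proof.* (a) The first assertions follow from (4). If $d_X(R,Y)\ge3$, then (4) also gives $\iota(R,Y)\ge\iota(X,Y)\ge2\iota(R,Y)$, which is impossible.

(b) Assign to $R\in\Omega(X,Y)$ the pair $(\iota(R,X),\iota(R,Y))$. By (4), both entries lie between $1$ and $\iota(X,Y)$. If $R,R'\in\Omega(X,Y)$ overlap, then $d_R(X,R')\ge4$ or $d_R(R',Y)\ge4$, so their pairs differ by (a).

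Distinct objects with the same pair are therefore orthogonal. Their classes in $K_0(\mathcal D_S)=\mathbb Z^I$ are orthogonal of square $2$ for the Euler form. So there are at most $|I|$ of them.

(c) Such a $T_j$ fixes both $E_i$ and $P_i$. ∎

## 5. An axis

Order $S$ arbitrarily and put
$$h=\prod_{s\in S}s^{30}\in A.$$
Let $n=|I|$. Then $h$ acts as $T_{i_1}^{30}\cdots T_{i_n}^{30}$, where $i_1,\dots,i_n$ is an enumeration of $I$. Extend $(i_a)$ periodically to all $a\in\mathbb Z$. Define $g_a\in\widetilde A$ and $R_a\in\mathcal S$ by
$$g_0=1,\qquad g_a=g_{a-1}T_{i_a}^{30},\qquad R_a=g_{a-1}E_{i_a}=g_aE_{i_a}.$$
Thus $hR_a=R_{a+n}$. Write $d_a=d_{R_a}$, and put
$$\mathbb A=\{R_a:a\in\mathbb Z\},\qquad\mathbf R=(R_1,\dots,R_n).$$

**Lemma 7.** *An element $g\in A$ is determined by the tuple $g\mathbf R$. No $X\in\mathcal X$ is orthogonal to $n$ consecutive objects $R_a$.*

*Proof.* An element fixing $\mathbf R$ commutes with $T_{R_1},\dots,T_{R_n}$. Since $g_a=T_{R_a}^{30}g_{a-1}$, it commutes with $g_1,\dots,g_n$. So it fixes every $E_{i_a}=g_a^{-1}R_a$, and is trivial by Corollary 4.

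Suppose $X$ is orthogonal to $R_{a+1},\dots,R_{a+n}$. Then $Y=g_a^{-1}X$ is orthogonal to $E_{i_{a+1}}$, so $Y=g_{a+1}^{-1}X$. Continuing, $Y$ is orthogonal to every $E_i$, hence to $\mathcal D_S$. But $gE_i$ and $gQ_i$ are never orthogonal to $gE_i\in\mathcal D_S$. ∎

Let $\prec$ be the partial order on $\mathbb Z$ generated by the relations $a\prec b$ for $a<b$ with $i_a\sim i_b$. Since $I$ is connected and has an edge,
$$a\prec a+n,\qquad\text{and}\qquad a\prec b\ \text{ whenever }b-a\ge n^2.\tag{7}$$
Incomparable indices have distinct, non-adjacent labels.

**Lemma 8.** *If $a\prec b\prec c$, then $d_b(R_a,R_c)\ge23$.*

*Proof.* First suppose both relations are covering relations. Then $i_a\sim i_b\sim i_c$.

Consider the integers $e$ with $b<e<c$. Those with $e\prec c$ are incomparable with $b$. The twists belonging to the remaining ones can be commuted to the right of these, and they fix $E_{i_c}$. A symmetric argument applies between $a$ and $b$. Hence
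$$g_{b-1}^{-1}R_a=uE_{i_a},\qquad g_{b-1}^{-1}R_c=T_{i_b}^{30}u'E_{i_c},$$
where $u,u'$ are products of powers of twists $T_j$ with $j\ne i_b$ and $j\not\sim i_b$. Both objects overlap $E_{i_b}$.

The objects $E_{i_a},E_{i_c}$ are equal or have $\iota\le1$. By (4), their twisting coordinates about $E_{i_b}$ differ by at most $3$. Corollary 6(c) now gives $d_b(R_a,R_c)\ge27$.

Along a chain of covering relations $a_0\prec\dots\prec a_k$, we claim that $d_{a_k}(R_{a_0},R_{a_{k-1}})\le2$. This is clear for $k=1$. If it holds for $k$, then $d_{a_k}(R_{a_0},R_{a_{k+1}})\ge25$, and Corollary 6(a) gives the claim for $k+1$. The same holds for descending chains.

In general, join $a$ to $b$ and $b$ to $c$ by chains of covering relations. The triangle inequality gives $d_b(R_a,R_c)\ge27-4$. ∎

Say that $X\in\mathcal X$ is *ahead of* $b$ if $d_b(X,R_c)\le2$ for some $c\succ b$. Say it is *behind* $b$ if $d_b(X,R_a)\le2$ for some $a\prec b$.

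If $X$ is ahead of $b$ and $a\prec b$, then $d_b(R_a,X)\ge21$. Corollary 6(a) then gives
$$X\text{ is ahead of }a,\qquad\iota(R_a,X)\ge2\iota(R_b,X),\qquad d_X(R_a,R_b)\le2\ \text{ if }X\in\mathcal S.\tag{8}$$
The symmetric statements hold for "behind".

**Lemma 9.** *Put $D=n^2+3n$. There is a function $p:\mathcal X\to\mathbb Z$ with $p(hX)=p(X)+n$, such that $X$ is ahead of every $b\le p(X)-D$ and behind every $b\ge p(X)+D$. Moreover,*
$$p(X)+D\le b\le p(Z)-D\ \Longrightarrow\ d_b(X,Z)\ge19,\tag{9}$$
$$|p(X)-p(Z)|\le2D+n^2\iota(X,Z)^2.\tag{10}$$

*Proof.* If $\iota(X,R_b)>0$, then $X$ is ahead of $b-n$ or behind $b+n$. This is clear if $X=R_b$. Otherwise Lemma 8 gives $d_b(R_{b-n},X)\ge4$ or $d_b(X,R_{b+n})\ge4$, and Corollary 6(a) applies.

By Lemma 7, it follows that for every integer $m$ at least one of the following holds:

* $X$ is ahead of some index in $[m-n,m-1]$;
* $X$ is behind some index in $[m+n,m+2n-1]$.

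The indices that $X$ is ahead of are bounded above. Otherwise (7) and (8) would give $\iota(R_0,X)\ge2^k$ for every $k$. Similarly, the indices it is behind are bounded below. So the first alternative holds for very negative $m$.

Let $p(X)$ be the largest index that $X$ is ahead of. Taking $m=p(X)+n+1$ shows that $X$ is behind some index at most $p(X)+3n$. The first assertion now follows from (7) and (8).

Statement (9) follows from Lemma 8 and the triangle inequality. Finally, the objects $R_b,R_{b+n},R_{b+2n},\dots$ overlap pairwise and so are distinct. Hence (9) gives $|p(X)-p(Z)|\le2D+n|\Omega(X,Z)|$, and Corollary 6(b) gives (10). ∎

In particular, no non-trivial power of $h$ fixes an object of $\mathcal X$. Let
$$C=\{g\in A:g^{-1}\langle h\rangle g\cap\langle h\rangle\neq1\}$$
be the commensurator of $\langle h\rangle$, and put $\theta_0=2D+2n$.

**Proposition 10.** *The index $[C:\langle h\rangle]$ is finite, and $\operatorname{diam}p(g\mathbb A)$ is uniformly bounded for $g\in A\setminus C$.*

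*Proof.* Let $\Omega^*$ be the set of $Z\in\mathcal S$ with $d_Z(R_a,R_b)\ge19$ for some $a,b$. It is $h$-invariant.

*For each $q$, only finitely many $Z\in\Omega^*$ have $p(Z)=q$.* Indeed, if $a<q-D-n^2$, then $d_Z(R_a,R_{q-D})\le2$ by (7) and (8). Similarly, $d_Z(R_a,R_{q+D})\le2$ if $a>q+D+n^2$. So $Z\in\Omega(R_{a'},R_{b'})$ for some $a',b'$ within $D+n^2$ of $q$. Now use Corollary 6(b).

Let $G^*$ be the set of $g\in A$ such that all entries of $g\mathbf R$ lie in $\Omega^*$. Multiplying $g\in G^*$ on the left by a power of $h$, we can arrange $0\le p(gR_1)<n$. By (10), all entries of $g\mathbf R$ then lie in a fixed finite set. By Lemma 7,
$$G^*=\langle h\rangle F\quad\text{for some finite }F\subset A.$$

Write $\delta(g)=\operatorname{diam}p(g\mathbb A)\in[0,\infty]$. This function is constant on double cosets of $\langle h\rangle$.

If $\delta(g)\ge\theta_0$, then (9) provides $a,b,k$ such that every entry $R$ of $h^k\mathbf R$ has $d_R(gR_a,gR_b)\ge19$. Thus $g^{-1}h^k\in G^*$. So $\delta\ge\theta_0$ on only finitely many double cosets, and the finite values of $\delta$ are bounded.

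If $\delta(g)=\infty$, there are infinitely many such $k$. For two of them, $k\ne k'$, the elements $g^{-1}h^k$ and $g^{-1}h^{k'}$ lie in the same coset $\langle h\rangle f$. Hence $g^{-1}h^{k-k'}g\in\langle h\rangle$, and $g\in C$. Conversely, if $g\in C$, then $g\mathbb A$ is invariant under a non-trivial power of $h$, so $\delta(g)=\infty$.

Therefore $C=\{\delta=\infty\}$ is a finite union of double cosets of $\langle h\rangle$. Since $C$ commensurates $\langle h\rangle$, each is a finite union of single cosets. ∎

## 6. Proofs of the main results

We use the following theorem of Bestvina, Bromberg, Fujiwara and Sisto.

**Theorem** ([BBFS, Theorems 3.5, 3.9, 3.10 and 4.1]). *Let $G$ act on a collection $\mathbf Y$ of metric spaces, preserving the metrics and a family of projections $\pi_Y(Y')\subseteq Y$, defined for $Y'\neq Y$. Put $d_Y^\pi(Y',Y'')=\operatorname{diam}(\pi_Y(Y')\cup\pi_Y(Y''))$. Suppose that for some $\theta$ and all distinct $Y,Y',Y''$:*

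* *(P0) $d_Y^\pi(Y',Y')\le\theta$;*
* *(P1) at most one of $d_Y^\pi(Y',Y'')$ and $d_{Y'}^\pi(Y,Y'')$ exceeds $\theta$;*
* *(P2) for fixed $Y',Y''$, only finitely many $Y$ have $d_Y^\pi(Y',Y'')>\theta$.*

*Then there are $G$-invariant functions $d_Y'$ with $|d'_Y-d_Y^\pi|\le2\theta$ such that the following hold for every $K\ge33\theta$.*

1. *The graph $\mathcal P_K$ on $\mathbf Y$, in which $Y',Y''$ are adjacent when $d'_Y(Y',Y'')\le K$ for all other $Y$, is a quasi-tree.*
2. *If the common stabilisers of pairs of distinct elements of $\mathbf Y$ have uniformly bounded order, the action on $\mathcal P_K$ is acylindrical.*
3. *Suppose $Y\in\mathbf Y$ and $\gamma_0,\gamma_1,\gamma_2\in G$ satisfy $d'_Y(\gamma_iY,\gamma_jY)>K$ and $d'_Y(\gamma_i^{-1}Y,\gamma_j^{-1}Y)>K$ for $i\ne j$. Then $G$ contains a free group of rank two with quasi-isometrically embedded orbits in $\mathcal P_K$.*

### Proof of Theorem A

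**The projections.** Let $\mathbf Y=A/C$. For a coset $Y$, define a pseudometric on $\mathcal X$ by
$$\rho_Y(X,Z)=\max_{g\in Y}|p(g^{-1}X)-p(g^{-1}Z)|.$$
The expression being maximised depends only on $g\langle h\rangle$, so the maximum exists. By (10),
$$\rho_Y(X,Z)\le2D+n^2\iota(X,Z)^2\qquad\text{for every }Y.\tag{11}$$
Associate to $Y$ the metric quotient of $(\mathcal X,\rho_Y)$. Let $\pi_Y(Y')$ be the image of $Y'\mathbb A=\bigcup_{g\in Y'}g\mathbb A$. These data are $A$-equivariant.

**Axiom (P0).** Let $c_1,\dots,c_r$ represent $C/\langle h\rangle$. If $Y'=gC\neq Y$, then $Y'\mathbb A$ is the union of the sets $gc_j\mathbb A$. Each has uniformly bounded $\rho_Y$-diameter by Proposition 10. The points $gc_jR_0$ are uniformly close to each other by (11). So $d_Y^\pi(Y',Y')\le\theta_1$ for a constant $\theta_1$. Put $\theta=\theta_0+2\theta_1$.

**Axioms (P1) and (P2).** Suppose $d_Y^\pi(Y',Y'')>\theta$. For some $g\in Y$, the sets $p(g^{-1}Y'\mathbb A)$ and $p(g^{-1}Y''\mathbb A)$ are separated by a gap longer than $\theta_0$. Apply (9) and multiply $g$ on the right by a suitable power of $h$. We obtain $g\in Y$ such that
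$$d_R(X,Z)\ge19\quad\text{for every entry $R$ of $g\mathbf R$ and all }X\in Y'\mathbb A,\ Z\in Y''\mathbb A.\tag{12}$$

Fix $X\in Y'\mathbb A$ and $Z\in Y''\mathbb A$. All entries of $g\mathbf R$ lie in the finite set $\Omega(X,Z)$. By Lemma 7 there are only finitely many possibilities for $g$, hence for $Y$. This proves (P2).

If also $d_{Y'}^\pi(Y,Y'')>\theta$, two applications of (12) give $R\in Y\mathbb A$ and $R'\in Y'\mathbb A$ with $d_R(R',Z)\ge19$ and $d_{R'}(R,Z)\ge19$. This contradicts Corollary 6(a), and proves (P1).

**Acylindricity.** For $g\notin C$, the subgroup $C\cap gCg^{-1}$ meets $\langle h\rangle$ trivially. Its order is therefore at most $[C:\langle h\rangle]$. So $A$ acts acylindrically on the quasi-tree $\mathcal P_K$ for every $K\ge33\theta$.

**The action is non-elementary.** A generator $s$ has infinite order and fixes $E_i$ for $i\in I_s$. No non-trivial power of $h$ fixes an object, so $s\notin C$. Put $\gamma_j=h^{jm}sh^{jm}$ for $j=0,1,2$. Then
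$$\gamma_jC=h^{jm}sC,\qquad\gamma_j^{-1}C=h^{-jm}s^{-1}C.$$
Within each of these two triples, all pairwise $d_C^\pi$-distances are at least $mn$. For large $m$, part 3 of the cited theorem applies.

**Parabolic subgroups have bounded orbits.** Let $J\subsetneq S$, and choose $Q=Q_l$ with $l\notin I_J$. Every $u\in A_J$ fixes $Q$, so $\iota(Q,uR_0)=\iota(Q,R_0)$. For $Y\neq C,uC$,
$$d_Y^\pi(C,uC)\le2\theta_1+\rho_Y(R_0,Q)+\rho_Y(Q,uR_0).$$
By (11), this is bounded independently of $u$ and $Y$. There are only finitely many $J$. For large $K$, every element of every proper $A_J$ therefore moves the vertex $C$ by at most one. Conjugates of these subgroups also have bounded orbits.

**Conjugacy classes.** Suppose $g\in A$ has a finite conjugacy class. Then for some $m\ge1$ it commutes with $s^m$ for every $s\in S$.

Fix $s$ and $i\in I_s$. By Theorem 5 and Corollary 6(c), $s^m$ increases $\operatorname{tw}_{E_i,P_i}$ by $m$. So an object of $\mathcal X$ fixed by $s^m$ cannot overlap $E_i$.

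For $l\notin I_s$, the object $g^{-1}Q_l$ is fixed by $s^m$ and is not $E_i$. Hence $\iota(Q_l,gE_i)=0$. For $Z\in\mathcal D_S$, the number $\iota(Q_l,Z)$ is the total multiplicity of $E_l$ in the cohomology of $Z$. This is because $\operatorname{Hom}^*(Q_l,E_j)$ is one-dimensional in degree $1$ for $j=l$, and zero otherwise. It follows that $gE_i\in\mathcal D_{\{s\}}$.

Thus $gE_i$ is not orthogonal to some $E_j$ with $j\in I_s$. Being fixed by $s^m$, it cannot overlap $E_j$, so it equals $E_j$. Therefore $g$ permutes the $E_i$, and $g=1$ by Corollary 4. ∎

### Proof of Corollary B

In spherical type, (1) is proved in [CW] and (2) in [CMM]. Assume that $A$ has infinite type. Its centre is trivial by Theorem A, so (1) follows.

For (2), let $J\subsetneq S$. Every element of $A_J\cap gA_Jg^{-1}$ moves each of the vertices $C$ and $gC$ by at most one. By acylindricity, this group is finite when the two vertices are far enough apart.

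For (3), acylindrically hyperbolic groups are SQ-universal. Those with no non-trivial finite normal subgroup have a simple reduced $C^*$-algebra with a unique trace [DGO, Os]. Theorem A supplies both hypotheses. Finally, if a finite-index subgroup of $A$ is a direct product, then one factor is finite [Os, Corollary 7.3]. The elements of that factor have finite conjugacy classes in $A$, so it is trivial. ∎

## References

* [BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).
* [BBFS] M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, *Acylindrical actions on projection complexes*, Enseign. Math. 65 (2019); arXiv:1711.08722.
* [BS] E. Brieskorn, K. Saito, *Artin-Gruppen und Coxeter-Gruppen*, Invent. Math. 17 (1972).
* [BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).
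* [Ca] M. Calvez, *Euclidean Artin–Tits groups are acylindrically hyperbolic*, Groups Geom. Dyn. 16 (2022).
* [CCFP] B. A. Cisneros de la Cruz, M. Cumplido, I. Foniqi, L. Paris, *Classification of Artin groups admitting retractions onto their parabolic subgroups*, arXiv preprint, March 2026.
* [CLM] M. Clay, C. Leininger, J. Mangahas, *The geometry of right-angled Artin subgroups of mapping class groups*, Groups Geom. Dyn. 6 (2012).
* [CM] R. Charney, R. Morris-Wright, *Artin groups of infinite type: trivial centers and acylindrical hyperbolicity*, Proc. Amer. Math. Soc. 147 (2019).
* [CMM] R. Charney, A. Martin, R. Morris-Wright, *Acylindrical hyperbolicity for Artin groups with a visual splitting*, Algebr. Geom. Topol. 26 (2026), 1507–1528.
* [Cr] J. Crisp, *Injective maps between Artin groups*, in Geometric Group Theory Down Under, de Gruyter, 1999.
* [CW] M. Calvez, B. Wiest, *Acylindrical hyperbolicity and Artin–Tits groups of spherical type*, Geom. Dedicata 191 (2017).
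* [DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).
* [Ha] T. Haettel, *XXL type Artin groups are CAT(0) and acylindrically hyperbolic*, Ann. Inst. Fourier 72 (2022).
* [HK] R. S. Huerfano, M. Khovanov, *A category for the adjoint representation*, J. Algebra 246 (2001).
* [HL] E. Heng, A. Licata, *Stability conditions on Calabi–Yau categories associated to Coxeter groups*, preprint, 2024.
* [Ke] A. Keating, *Dehn twists and free subgroups of symplectic mapping class groups*, J. Topol. 7 (2014).
* [KO] M. Kato, S. Oguni, *Acylindrical hyperbolicity and the centers of Artin groups that are not free of infinity*, arXiv:2406.09432.
* [Ma] J. Mastrocola, *Negative curvature in locally reducible Artin groups*, arXiv:2405.00173.
* [OA] OpenAI, announcements on parabolic intersections, the word problem and the $K(\pi,1)$ conjecture for Artin groups, 2026. See the introduction of S. O'Brien, *The dual Artin isomorphism for Artin groups of XL type*, arXiv:2606.13296.
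* [Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).
* [Pa] L. Paris, *Artin monoids inject in their groups*, Comment. Math. Helv. 77 (2002).
* [ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).
* [Va] N. Vaskou, *Acylindrical hyperbolicity for Artin groups of dimension 2*, Geom. Dedicata 216 (2022).
* [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
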